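\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\s}{\sigma}
\newcommand{\La}{\Lambda}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}

\title{Box-crossings and sharp thresholds\\ without positive association}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider spin percolation under an arbitrary weakly mixing, finite-range Gibbs measure on the square or triangular lattice, invariant under the rotations of the lattice. Either one of the two colors has exponential decay, or the box-crossing property holds, and the threshold between these regimes is sharp. No correlation inequality is assumed, and the interaction need not be small. The main tool is valid in every dimension: a finite-range Gibbs measure with a logarithmic Sobolev inequality satisfies the FKG inequality up to a power.
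\end{abstract}

\section{Introduction}\label{sec:intro}

The analysis of a planar percolation model usually has two steps. One is a sharp-threshold inequality. The other is a Russo--Seymour--Welsh (RSW) estimate, which turns crossings of short boxes into crossings of long ones. Graham and Grimmett \cite{GG} supplied the first step for measures satisfying the FKG lattice condition. They applied it to the random-cluster model and to Higuchi's theorem on the Ising model, and they identified the second step as the difficulty for dependent models. Both steps are now well understood in the presence of the FKG inequality, see \cite{BDC,DRT,Tas,KST}. In its absence, and leaving aside special models, RSW estimates have to our knowledge been available only near product measure \cite{BG}.

In this paper we dispense with positive association throughout the regime to which Higuchi's theorem belongs, namely that of weak mixing. The interaction may be antiferromagnetic, frustrated or many-body. We prove that every such planar model is subcritical, supercritical, or has the box-crossing property, and that the last case is a sharp threshold between the other two (Theorems \ref{thm:tri} and \ref{thm:sharp}).

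The reason is that these measures are closer to being positively associated than one might expect. Whatever the signs of the couplings, there is a constant $\gamma$ such that
\begin{equation}\label{eq:pfkg}
\mu(A_1\cap\dots\cap A_k)\ \ge\ \prod_{i=1}^k\mu(A_i)^{\gamma}
\end{equation}
for every $k$ and all increasing local events $A_1,\dots,A_k$. The constant does not depend on the number of events or on the sizes of their supports. This inequality is proved in Section \ref{sec:corr}, in all dimensions. In Section \ref{sec:rsw} we show that it suffices for an RSW theorem. Applications to antiferromagnets and to Gaussian fields are given in Sections \ref{sec:af} and \ref{sec:gauss}.

\section{The models}\label{sec:models}

\subsection{Gibbs measures}
Let $\LL$ be $\ZZ^d$ or the triangular lattice $\TT$, with edges of unit length and a vertex at the origin. Let $S$ be a finite set of spin values. An \emph{interaction} is a translation-invariant family of functions $U_X:S^X\to\mathbb R$, indexed by the finite sets $X\subset\LL$, which vanish when the diameter of $X$ exceeds some constant. For finite $\La\subset\LL$ and $\xi\in S^\LL$, let
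\[
\mu^\xi_\La(\s)\propto\exp\Big(-\sum_{X\cap\La\ne\varnothing}U_X(\s_X)\Big),\qquad \s=\xi\text{ off }\La .
\]
A \emph{Gibbs measure} is a probability measure $\mu$ with these conditional distributions. A function or event is \emph{local} if it depends on finitely many coordinates.

The interaction is \emph{weakly mixing} if there exist $C_0,c_0>0$ such that
\begin{equation}\label{eq:wm}
\|\mu_\La^\xi-\mu_\La^{\xi'}\|_\Delta\le C_0\sum_{x\in\Delta}e^{-c_0\,\mathrm{dist}(x,\La^{\mathrm c})},\qquad \Delta\subseteq\La,
\end{equation}
for all finite $\La$ and all $\xi,\xi'$. The left side is the total variation distance between the marginals on $\Delta$. Weak mixing implies that the Gibbs measure is unique. It follows from Dobrushin's condition \cite[Chapter 8]{Geo}, and it holds for the ferromagnetic Ising model at all $\beta<\beta_{\mathrm c}$.

Write $|\nabla_xf|(\s)$ for the largest change in $f(\s)$ that can be produced by altering the coordinate $x$, and let $\Ent(g)=\mu(g\log g)-\mu(g)\log\mu(g)$. We say that $\mu$ satisfies a \emph{logarithmic Sobolev inequality} if, for some $C_1$ and all local $f$,
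\begin{equation}\label{eq:lsi}
\Ent(f^2)\le C_1\sum_x\mu\big(|\nabla_xf|^2\big).
\end{equation}
This is implied by the usual inequality for Glauber dynamics. We shall use the following theorem of Martinelli, Olivieri and Schonmann \cite{MOS}, which rests in part on \cite{MO}. It applies to $\TT$ after a linear change of coordinates.

\begin{theorem}[\cite{MOS,MO}]\label{thm:mos}
In two dimensions, the Gibbs measure of a weakly mixing interaction satisfies \eqref{eq:lsi}.
\end{theorem}

\subsection{Colorings}
Let $\LL$ be $\ZZ^2$ or $\TT$, and let $\varrho$ be the rotation about the origin through $\pi/2$ or $\pi/3$, respectively. Partition $S$ into two nonempty classes, \emph{black} and \emph{white}. A spin configuration then colors the sites.

The \emph{tile} of a site is its closed Voronoi cell, a square or a hexagon. The white region is the union of the white tiles, and the black region is its complement. A black or white \emph{path} is a continuous curve in the corresponding region. On $\TT$ this gives the usual connectivity for both colors. On $\ZZ^2$ it gives nearest-neighbor connectivity for black and $*$-connectivity for white. Paths of opposite colors are disjoint. We use the standard duality: a rectangle has a crossing of one color between two opposite sides if and only if it has no crossing of the other color between the other two sides.

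Let $B(z,r)$ be the closed disc with center $z$ and radius $r$, and let $B(r)=B(0,r)$. For a color $c$, define
\begin{align*}
A^c(n)&=\{\text{a path of color $c$ joins $B(n)$ to $\pd B(2n)$}\},\\
O^c(n)&=\{\text{a path of color $c$ joins $B(1)$ to $\pd B(n)$}\}.
\end{align*}
The translate of an event $E$ by $z\in\LL$ is written $z+E$. Under a law $\PP$ on colorings, the color $c$ has \emph{exponential decay} if $\limsup_n n^{-1}\log\PP(O^c(n))<0$. We say that $\PP$ has the \emph{box-crossing property} if for every $t\ge1$ there exists $\eta>0$ with the following property. For all large $n$ and for each color, every $tn\times n$ rectangle, in any position and orientation, is crossed lengthwise by that color with probability at least $\eta$.

\subsection{Earlier work}
For the ferromagnetic Ising model on $\ZZ^2$ with $\beta<\beta_{\mathrm c}$, Higuchi \cite{Hig} proved that there is a critical external field. On each side of it one color percolates and the other has exponential decay, and at the critical field neither percolates. Later treatments of the off-critical statements are found in \cite{vdB,GG}. All these arguments use the FKG inequality, as does the general RSW theorem of K\"ohler-Schindler and Tassion \cite{KST}.

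Less is known without it. Beffara and Gayet \cite{BG} obtained the box-crossing property for perturbative families, including the antiferromagnetic Ising model at sufficiently high temperature. Crawford, Glazman, Harel and Peled \cite{CGHP} proved that the antiferromagnetic Ising model on $\TT$ has macroscopic domain walls when $|\beta|\le\frac14\log 3$, by a method special to that family of loop models. Muirhead, Rivera and Vanneuville \cite{MRV} located the critical level of smooth Gaussian fields with sign-changing covariances, leaving open the behavior at that level. Klausen and Kravitz \cite{KK} proved a non-coexistence theorem in half-planes.

\section{Box-crossings for Gibbs measures}\label{sec:main}

In this section $\LL$ is $\ZZ^2$ or $\TT$, the interaction is weakly mixing and invariant under $\varrho$, and $\PP$ is the law of the coloring under the Gibbs measure $\mu$.

\begin{theorem}\label{thm:tri}
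Exactly one of the following holds.
\begin{enumerate}
\item[(a)] Black has exponential decay, and there is almost surely an infinite white cluster.
\item[(b)] White has exponential decay, and there is almost surely an infinite black cluster.
\item[(c)] $\PP$ has the box-crossing property, and there exist $\alpha,C>0$ such that, for both colors,
\[
C^{-1}n^{-1}\le\PP(O^c(n))\le Cn^{-\alpha},\qquad n\ge2.
\]
In particular, all clusters are almost surely finite.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor:sym}
Let $\LL=\TT$. If some permutation of $S$ preserves the interaction and exchanges the two classes, then (c) holds.
\end{cor}

Indeed, the symmetry makes (a) and (b) equivalent.

An external field need not act monotonically on a general Gibbs measure, so we describe the threshold with a parameter that does. For $s\in[0,1)$, let $\PP_s$ be the law obtained from $\PP$ by turning each white site black, independently, with probability $s$. For $s\in(-1,0]$, turn each black site white with probability $|s|$.

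\begin{theorem}\label{thm:sharp}
There exists $s_{\mathrm c}\in(-1,1)$ such that $\PP_s$ satisfies (a) for $s<s_{\mathrm c}$, (c) for $s=s_{\mathrm c}$, and (b) for $s>s_{\mathrm c}$.
\end{theorem}

Thus a model in case (c) is critical, in that an arbitrarily small sprinkling of either color makes that color percolate. We do not claim that a one-parameter family of external fields contains only one critical value. Nor do the theorems cover measures that are not finite-range Gibbs, such as the random-cluster model with $q<1$.

\section{Box-crossings in antiferromagnets}\label{sec:af}

The Ising model on $\TT$ has weight $\exp(\beta\sum_{\langle x,y\rangle}\s_x\s_y)$ with $\s_x=\pm1$, and its ferromagnetic critical point is $\beta_{\mathrm c}=\frac14\log3$. For $\beta<0$ it is frustrated, and neighboring spins are negatively correlated. The $q$-state Potts antiferromagnet has weight $\exp(-\beta\sum_{\langle x,y\rangle}1_{\{\s_x=\s_y\}})$ with $\beta>0$.

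\begin{theorem}\label{thm:af}
Case (c) of Theorem \ref{thm:tri} holds for each of the following models on $\TT$.
\begin{enumerate}
\item[(i)] The Ising model with $-\beta_{\mathrm c}<\beta<0$, the plus spins being black.
\item[(ii)] The Potts antiferromagnet with even $q\ge14$, at every $\beta\in(0,\infty)$, half of the spin values being black.
\end{enumerate}
\end{theorem}

The domain walls in (i) form the loop $O(1)$ model with edge-weight $x=e^{-2\beta}\in(1,\sqrt3)$. Part (i) extends the estimate of \cite{BG} to an explicit interval of temperatures. On that interval it strengthens the macroscopic loops of \cite{CGHP} to the full box-crossing property. By Corollary \ref{cor:sym}, the conclusion holds at every $\beta<0$ at which the model is weakly mixing. We have not proved weak mixing for $\beta\le-\beta_{\mathrm c}$.

\section{The FKG inequality up to a power}\label{sec:corr}

In this section the dimension is arbitrary. Give $S$ a total order, which may vary from site to site, and give $S^\LL$ the product order.

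\begin{theorem}\label{thm:fkg}
Let $\mu$ be a Gibbs measure satisfying \eqref{eq:lsi}. There exists $\gamma\ge1$, independent of the orders, such that \eqref{eq:pfkg} holds for every $k$ and all increasing local events $A_1,\dots,A_k$.
\end{theorem}

Reversing the orders gives the same statement for decreasing events. Some hypothesis such as \eqref{eq:lsi} is needed. Consider the symmetric mixture of the two staggered states of the low-temperature Ising antiferromagnet on $\ZZ^2$. The even sites of a large box have positive total spin with probability close to $\frac12$, and so do the odd sites. The two events occur together with probability close to $0$.

We shall write $\mu$ as a mixture of product measures, apply Harris' inequality to each of them, and show that the logarithm of a conditional probability cannot fluctuate too much. The mixture is in the spirit of the Edwards--Sokal coupling \cite{ES}. The fluctuation bound is a reverse hypercontractive estimate (compare \cite{Bor,MOSen}), and we prove it by the entropy method for self-bounding functions \cite{BLM}. The concentration of conditional crossing probabilities has been studied for Voronoi percolation in \cite{AGMT}.

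\subsection{A mixture of product measures}
Let $\mathcal X$ be the collection of sets $X$ with $U_X\not\equiv0$. It is finite up to translation. For $a,b\in S$, put $k(a,b)=1$ if $a=b$ and $k(a,b)=\eps$ otherwise, and let
\[
Q_X(s,t)=\prod_{x\in X}k(s_x,t_x),\qquad s,t\in S^X .
\]
As $\eps\downarrow0$, the matrix $Q_X$ tends to the identity, so $Q_X^{-1}e^{-U_X}$ tends to the positive vector $e^{-U_X}$. We may therefore fix $\eps>0$ such that, for every $X\in\mathcal X$,
\[
e^{-U_X(s)}=\sum_{t\in S^X}Q_X(s,t)\,c_X(t)\qquad\text{with all }c_X(t)>0 .
\]
Sample $\s$ from $\mu$. Given $\s$, sample independent variables $\tau_X\in S^X$, $X\in\mathcal X$, where $\tau_X$ takes the value $t$ with probability
\begin{equation}\label{eq:tau}
e^{U_X(\s_X)}\,Q_X(\s_X,t)\,c_X(t).
\end{equation}
Let $P_\tau$ be the conditional law of $\s$ given $\tau=(\tau_X)$, and let $\EE$ denote expectation for the joint law.

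\begin{lem}\label{lem:prod}
$P_\tau$ is the product measure with marginals
\[
P_\tau(\s_x=a)\propto\prod_{X\ni x}k(a,\tau_X(x)).
\]
In particular, these probabilities are bounded below by a constant $\pi_0>0$.
\end{lem}

\begin{proof}
Let $\La$ be finite, and condition on $\tau$ and on the spins outside $\La$. The weight of $\s_\La$ is the product, over the sets $X$ meeting $\La$, of $e^{-U_X(\s_X)}$ and \eqref{eq:tau} with $t=\tau_X$. The exponentials cancel. What remains is proportional to $\prod_{x\in\La}\prod_{X\ni x}k(\s_x,\tau_X(x))$, which does not involve the spins outside $\La$.
\end{proof}

\subsection{Lower bounds for conditional probabilities}

\begin{prop}\label{prop:rev}
Assume \eqref{eq:lsi}. There exist $\gamma\ge1$ and $\lambda_0>0$ such that, for every local function $f:S^\LL\to[0,1]$ that is not identically zero,
\begin{equation}\label{eq:rev}
\EE\log P_\tau(f)\ge\gamma\log\mu(f),\qquad \EE\big[P_\tau(f)^{-\lambda_0}\big]\le\mu(f)^{-2}.
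\end{equation}
\end{prop}

\begin{proof}
Let $u=-\log P_\tau(f)\ge0$. By Lemma \ref{lem:prod}, $u$ is finite and depends on finitely many of the $\tau_X$.

\emph{Step 1: a logarithmic Sobolev inequality.} For $X\in\mathcal X$, let $\zeta_X=(\zeta_X(s):s\in S^X)$ have independent entries, with $\zeta_X(s)$ distributed as in \eqref{eq:tau} when $\s_X=s$. Take the $\zeta_X$ independent of each other and of $\s$, and realize $\tau$ by $\tau_X=\zeta_X(\s_X)$. Each $\zeta_X$ takes finitely many values, and only finitely many laws occur up to translation. These laws therefore satisfy a logarithmic Sobolev inequality with a common constant. Entropy is subadditive over independent factors. Hence, for some $C_2$ and every local function $F$ of $(\s,\zeta)$,
\begin{equation}\label{eq:lsi2}
\Ent(F^2)\le C_2\sum_i\EE|\nabla_iF|^2,
\end{equation}
where $i$ runs over the coordinates $\LL\cup\mathcal X$ of $(\s,\zeta)$.

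\emph{Step 2: the gradient of $u$.} We claim that, for constants $W,C_3$ independent of $f$,
\begin{equation}\label{eq:grad}
|\nabla_iu|\le\log W,\qquad \sum_i|\nabla_iu|^2\le C_3\,u .
\end{equation}
Put $D_i=X$ if $i=X\in\mathcal X$, and $D_i=\bigcup_{X\ni x}X$ if $i=x\in\LL$. These sets have bounded size, and each site lies in at most $N$ of them, for some constant $N$.

Altering the coordinate $i$ changes $\tau$ to some $\tau'$, and changes the marginals of $P_\tau$ only on $D_i$. Thus $P_{\tau'}=wP_\tau$, where $w$ is a function of the spins in $D_i$ with $P_\tau(w)=1$ and $W^{-1}\le w\le W$. Here $W=\pi_0^{-\max_i|D_i|}$. Let $\nu$ be the probability measure $fP_\tau/P_\tau(f)$. Then
\[
u(\tau')-u(\tau)=-\log\nu(w),
\]
which gives the first bound in \eqref{eq:grad}. Moreover,
\[
|\log\nu(w)|\le W|\nu(w)-P_\tau(w)|\le W^2\|\nu-P_\tau\|_{D_i}.
\]
Let $H_D$ be the relative entropy of the marginal of $\nu$ on $D$ with respect to that of $P_\tau$. By Pinsker's inequality, $|\nabla_iu|^2\le\frac12W^4H_{D_i}$.

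Order the sites, beginning with those on which $f$ depends. Let $h_x$ be the $\nu$-average of the relative entropy of $\nu(\s_x\in\cdot\mid\s_y,\,y<x)$ with respect to $P_\tau(\s_x\in\cdot)$. Since $P_\tau$ is a product measure, the chain rule and the convexity of relative entropy give $H_D\le\sum_{x\in D}h_x$. The chain rule gives also
\[
\sum_xh_x=\nu\Big(\log\frac f{P_\tau(f)}\Big)\le u,
\]
because $f\le1$. Hence $\sum_iH_{D_i}\le Nu$, and \eqref{eq:grad} follows.

\emph{Step 3: integration.} Let $|\lambda|\le1$ and $F=e^{\lambda u/2}$. The first bound in \eqref{eq:grad} implies that
\[
|\nabla_iF|\le\tfrac12|\lambda|W^{1/2}|\nabla_iu|\,F .
\]
By \eqref{eq:lsi2} and the second bound, there is a constant $C\ge1$, independent of $f$, such that
\begin{equation}\label{eq:self}
\Ent(e^{\lambda u})\le C\lambda^2\,\EE\big[ue^{\lambda u}\big].
\end{equation}
In terms of $\psi(\lambda)=\log\EE e^{\lambda u}$, this reads $\lambda\psi'-\psi\le C\lambda^2\psi'$. Equivalently, the function
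\[
g(\lambda)=\Big(\frac1\lambda-C\Big)\psi(\lambda),\qquad g(0)=\EE u,
\]
is nonincreasing on $[-1,1]$. Since $\EE e^{-u}=\mu(f)$, we have $g(-1)=(1+C)\log(1/\mu(f))$. The inequality $g(0)\le g(-1)$ is the first claim in \eqref{eq:rev}, with $\gamma=1+C$. With $\lambda_0=1/(2C)$ we have $C\psi(\lambda_0)=g(\lambda_0)\le g(-1)$, and this gives the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fkg}]
We may assume that no $A_i$ is empty. By Harris' inequality for $P_\tau$, Jensen's inequality, and \eqref{eq:rev},
\[
\mu\Big(\bigcap_iA_i\Big)\ge\EE\prod_iP_\tau(A_i)\ge\exp\Big(\sum_i\EE\log P_\tau(A_i)\Big)\ge\prod_i\mu(A_i)^\gamma.\qedhere
\]
\end{proof}

\section{An RSW theorem}\label{sec:rsw}

Let $\LL$ be $\ZZ^2$ or $\TT$. Call one color \emph{primal} and the other \emph{dual}, and write $A(n)$ and $A^*(n)$ for the corresponding events $A^c(n)$. An event is increasing if it is preserved when sites are made primal. No Gibbs or mixing property is assumed in this section.

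\begin{theorem}\label{thm:rsw}
Let $\PP$ be a law on colorings that is invariant under translations and under $\varrho$, and that satisfies \eqref{eq:pfkg} for increasing local events. If $\liminf_n\PP(A(n))>0$, then for every $\theta\in(0,1)$,
\begin{equation}\label{eq:rsw}
\liminf_{n\to\infty}\PP\big(\text{no dual path of diameter at least $\theta n$ meets $B(n)$}\big)>0 .
\end{equation}
\end{theorem}

A $tn\times n$ rectangle lies, after a lattice translation, in $B((t+1)n)$. By duality, \eqref{eq:rsw} therefore implies the primal half of the box-crossing property.

The proof adapts the central idea of K\"ohler-Schindler and Tassion \cite{KST}, in which near-crossings with small gaps are passed from scale to scale. The geometry used here is different, and it needs no reflection symmetry. A circuit of one color with a few small gaps forces the paths of the other color to pass through those gaps. Paths with accurately located ends may then be assembled into a larger circuit with gaps of the same size.

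\begin{proof}
Choose $\delta>0$ and $n_0\ge2$ such that $\PP(A(n))\ge\delta$ for $n\ge n_0$. Put
\[
M=160,\qquad R=300,\qquad K=100R .
\]
Fix for the moment a gap radius $r>0$. All scales below are at least $\max\{r,n_0\}$.

For $F\subset\LL\cap B(Rm)$ with $|F|\le M$, let $G(F,m)$ be the increasing local event that every dual path from $B(m)$ to $\pd B(Rm)$ meets $\bigcup_{z\in F}B(z,r)$. We call this event a primal \emph{fence}. The dual fence $G^*(F,m)$ is defined in the same way with primal paths.

A vector $v\in\LL$ is \emph{$n$-admissible} if $n/2\le|v|\le5n$. For such $v$ and $z\in\LL$, the primal \emph{link} $L_n(z,v)$ is the event that some primal path in $B(z,5n)$ joins $B(z,r)$ to $B(z+v,r)$. The dual link $L_n^*(z,v)$ is defined with a dual path. The probability of a link does not depend on $z$, and is unchanged when $v$ is replaced by $\varrho v$.

\emph{Step 1: links make fences.} Let $v$ be $n$-admissible. Let $F_v=\{z_1,\dots,z_M\}$ consist of the points $iv+j\varrho v$ with $i,j\in\ZZ$ and $\max\{|i|,|j|\}=20$. They are listed in cyclic order around the parallelogram that they bound, with $z_{M+1}=z_1$. Each difference $z_{l+1}-z_l$ is the image of $v$ under a power of $\varrho$. Every point of the boundary of the parallelogram has modulus between $8n$ and $200n$. We claim that
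\begin{equation}\label{eq:lf}
\bigcap_{l=1}^ML_n(z_l,z_{l+1}-z_l)\subseteq G(F_v,n),
\end{equation}
and likewise for dual links and fences.

Extend the path of the $l$th link by straight segments in $B(z_l,r)$ and $B(z_{l+1},r)$, so that it runs from $z_l$ to $z_{l+1}$. The extended path lies in the convex set $B(z_l,6n)$, which avoids both $B(n)$ and $\pd B(Rn)$. The concatenation of these paths is thus homotopic to the boundary of the parallelogram, in the open annulus between $B(n)$ and $\pd B(Rn)$. It therefore meets every path from $B(n)$ to $\pd B(Rn)$. A dual path can meet it only on the added segments, and \eqref{eq:lf} follows.

\emph{Step 2: fences make links.} Let $n=Km$, and let $Z$ be a maximal $(m/2)$-separated subset of $\LL\cap B(2n+1)$. The discs $B(x,m)$, $x\in Z$, cover $B(2n)$, and $|Z|\le J$ for an absolute constant $J$. We claim that, for any $F$ as above,
\begin{equation}\label{eq:fl}
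A(n)\cap\bigcap_{x\in Z}\big(x+G^*(F,m)\big)\ \subseteq\ \bigcup_{(z,v)\in\mathcal I}L_n(z,v),
\end{equation}
where $\mathcal I$ is a deterministic set of at most $J^2M^2$ pairs, each with $v$ $n$-admissible. The same holds with the colors exchanged.

Take a primal path in $B(2n)$ from $B(n)$ to $\pd B(2n)$. Its ends are at a distance between $n$ and $3n$, and they lie in discs $B(x,m)$ and $B(y,m)$ with $x,y\in Z$. The path leaves both $B(x,Rm)$ and $B(y,Rm)$. Because of the two fences, it meets $B(x+f,r)$ and $B(y+f',r)$ for some $f,f'\in F$. Since $Rm=n/100$, the vector $v=y+f'-x-f$ is $n$-admissible, and $B(2n)\subseteq B(x+f,5n)$. Hence $L_n(x+f,v)$ occurs. There are at most $J^2M^2$ choices of $(x,y,f,f')$, so \eqref{eq:fl} is proved.

\emph{Step 3: passing to the next scale.} Define
\[
b=\frac\delta{2J},\qquad \kappa=\frac\delta{2J^2M^2},\qquad a=\kappa^{\gamma M},\qquad \eps=a^{\gamma J}\Big(\frac bM\Big)^{\gamma J^2M^2}.
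\]
These constants do not depend on $r$. Call a scale $m$ \emph{fenced} if there exist $F$ and $F^*$ with
\[
\PP(G(F,m))\ge a,\qquad \PP(G^*(F^*,m))\ge1-b .
\]
We claim that, if $m$ is fenced and $n=Km$ satisfies $\PP(A^*(n))>1-\eps$, then $n$ is fenced.

With $F^*$ in place of $F$, the left side of \eqref{eq:fl} has probability at least $\delta-Jb=\delta/2$. Some $n$-admissible $v$ therefore has $\PP(L_n(0,v))\ge\kappa$. By \eqref{eq:lf} and \eqref{eq:pfkg}, $\PP(G(F_v,n))\ge a$.

Next, let $v^*$ maximize $\PP(L_n^*(0,\cdot))$ over the $n$-admissible vectors, and write the maximum as $1-\eta$. Apply \eqref{eq:fl} with the colors exchanged. If the primal fences $x+G(F,m)$, $x\in Z$, all occur and none of the dual links indexed by $\mathcal I$ occurs, then $A^*(n)$ fails. All these requirements are increasing, so \eqref{eq:pfkg} gives
\[
\eps>1-\PP(A^*(n))\ge a^{\gamma J}\eta^{\gamma J^2M^2}.
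\]
Thus $\eta<b/M$. By the dual form of \eqref{eq:lf} and a union bound, $\PP(G^*(F_{v^*},n))\ge1-b$. The claim is proved.

\emph{Step 4: closing the gaps.} Let $n_j=K^jn_0$ and $\varphi_j=1-\PP(A^*(n_j))$. A site is primal with positive probability, since $\PP(A(n_0))>0$. By \eqref{eq:pfkg}, so is any finite set of sites, whence $\varphi_0>0$. Put $\eps'=\min\{\eps,\varphi_0\}$. Let $D(n)$ be the increasing local event that no dual path joins $B(n)$ to $\pd B(Rn)$. We claim that
\begin{equation}\label{eq:D}
\PP(D(n_j))\ge\big(a(\eps')^M\big)^\gamma,\qquad j\ge0.
\end{equation}
This is clear if $\varphi_j\ge\eps'$. Otherwise, let $i$ be the largest index less than $j$ with $\varphi_i\ge\eps'$, and take $r=n_i$. The scale $n_i$ is then fenced with $F=F^*=\{0\}$, since both fences are sure events. By Step 3, the scales $n_{i+1},\dots,n_j$ are fenced.

Choose $F$ with $\PP(G(F,n_j))\ge a$. Suppose that $G(F,n_j)$ occurs and that $z+A^*(r)$ fails for each $z\in F$. A dual path from $B(n_j)$ to $\pd B(Rn_j)$ would meet some $B(z,r)$ with $z\in F$. Having diameter greater than $4r$, it would also leave $B(z,2r)$, which is impossible. Hence $D(n_j)$ occurs, and \eqref{eq:D} follows from \eqref{eq:pfkg}.

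Finally, given $\theta$ and large $n$, take the largest $j$ with $2Rn_j<\theta n$. Cover $B(n)$ by discs $B(z,n_j)$ with $z\in\LL$, their number being bounded in terms of $\theta$ alone. If $z+D(n_j)$ occurs for each of them, then no dual path of diameter at least $\theta n$ meets $B(n)$. Now \eqref{eq:rsw} follows from \eqref{eq:D} and \eqref{eq:pfkg}.
\end{proof}

\section{Proofs of Theorems \ref{thm:tri} and \ref{thm:sharp}}\label{sec:pf}

We treat all the laws $\PP_s$ together, noting that $\PP_0=\PP$. Since $\mu$ is unique, each $\PP_s$ is invariant under translations and under $\varrho$. By Theorem \ref{thm:mos}, the results of Section \ref{sec:corr} apply to $\mu$.

Let $P_{\tau,s}$ be the conditional law, given $\tau$, of the recolored configuration. It is a product measure. If $\pi_x$ is the $P_\tau$-probability that $x$ is black, then $x$ is black under $P_{\tau,s}$ with probability
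\begin{equation}\label{eq:ps}
p_x(s)=\begin{cases}\pi_x+s(1-\pi_x),&s\ge0,\\ (1+s)\pi_x,&s\le0,\end{cases}
\qquad\text{where }\pi_0\le\pi_x\le1-\pi_0 .
\end{equation}
For a local event $E$ of the recolored configuration, apply Proposition \ref{prop:rev} with $f(\s)$ the conditional probability of $E$ given $\s$. When $\PP_s(E)>0$, we obtain
\begin{equation}\label{eq:revs}
\EE\log P_{\tau,s}(E)\ge\gamma\log\PP_s(E),\qquad \EE\big[P_{\tau,s}(E)^{-\lambda_0}\big]\le\PP_s(E)^{-2}.
\end{equation}
As in the proof of Theorem \ref{thm:fkg}, it follows that $\PP_s$ satisfies \eqref{eq:pfkg} with either color as the primal one.

The first lemma is a standard finite-size criterion.

\begin{lem}\label{lem:fs}
There exist $\delta>0$ and $n_0$, independent of $s$, such that a color $c$ has exponential decay under $\PP_s$ if and only if $\PP_s(A^c(n))<\delta$ for some $n\ge n_0$.
\end{lem}

\begin{proof}
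Exponential decay implies $\PP_s(A^c(n))\to0$, by a union bound. For the converse, let $n\ge2$ and let $Z$ be a maximal $(n/2)$-separated subset of $\LL$. Every point of the plane is within distance $n$ of $Z$. Any disc of radius $12n$ contains at most $N$ points of $Z$, where $N$ is an absolute constant. Put $\delta=1/(4N)$.

Consider a path of color $c$ from $B(1)$ to $\pd B(t)$. Choose $z_0\in Z$ within distance $n$ of its starting point. As long as the endpoint of the path lies outside $B(z_i,11n)$, choose $z_{i+1}\in Z$ within distance $n$ of the last point of the path on $\pd B(z_i,11n)$. The $z_i$ are at mutual distances at least $10n$, and consecutive ones are at distance at most $12n$. With $k=\lfloor t/(12n)\rfloor-2$, the events $z_i+A^c(n)$ occur for all $i<k$.

There are at most $N^k$ possible sequences $(z_0,\dots,z_{k-1})$. Suppose that $\PP_s(A^c(n))<\delta$. By \eqref{eq:wm}, if $n\ge n_0$ and $n_0$ is large enough, then $z_i+A^c(n)$ has conditional probability at most $2\delta$ given the spins and colors outside $B(z_i,5n)$. Therefore $\PP_s(O^c(t))\le(2\delta N)^k=2^{-k}$.
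\end{proof}

Call $s$ \emph{critical} if neither color has exponential decay under $\PP_s$. For critical $s$, Lemma \ref{lem:fs} gives $\PP_s(A^c(n))\ge\delta$ for both colors and all $n\ge n_0$. By Theorem \ref{thm:rsw}, \eqref{eq:rsw} then holds with either color as the primal one. In particular, $\PP_s$ has the box-crossing property.

\begin{lem}\label{lem:arm}
Let $s$ be critical. There exist $\alpha,C>0$ such that, for each color $c$ and all $n\ge2$, the bound
\[
P_{\tau,s}(O^c(n))\le Cn^{-\alpha}
\]
holds outside a set of $\tau$ of probability at most $Cn^{-3}$.
\end{lem}

\begin{proof}
By \eqref{eq:rsw}, there exist $t_0\ge2$ and $\eta>0$ such that $\PP_s(A^c(t))\le1-\eta$ for all $t\ge t_0$. Let $E_j$ be the complement of $A^c(4^jt_0)$, and let $k$ be the largest integer with $2\cdot4^kt_0\le n$. We may assume that $k\ge1$. The events $E_1,\dots,E_k$ depend on disjoint sets of tiles, so they are independent under $P_{\tau,s}$. None of them occurs on $O^c(n)$.

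By \eqref{eq:pfkg}, $\PP_s(\bigcap_jE_j)\ge\eta^{\gamma k}$. By Markov's inequality and the second part of \eqref{eq:revs}, the probability that
\[
\prod_{j=1}^kP_{\tau,s}(E_j)<e^{-Tk}
\]
is at most $(e^{-\lambda_0T}\eta^{-2\gamma})^k$. Fix $T$ so that this is at most $4^{-3k}$. For all other $\tau$, at least $k/2$ of the $E_j$ have $P_{\tau,s}(E_j)\ge e^{-2T}$, and thus
\[
P_{\tau,s}(O^c(n))\le(1-e^{-2T})^{k/2}.
\]
The lemma follows, since $4^k$ is comparable to $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tri}]
We prove the statement for each $\PP_s$. Suppose that black has exponential decay. By duality and the Borel--Cantelli lemma, the rectangles $[0,2^{k+1}]\times[0,2^k]$ and $[0,2^k]\times[0,2^{k+1}]$ have white lengthwise crossings for all large $k$, almost surely. These crossings form an infinite white cluster, so (a) holds. Similarly, (b) holds if white has exponential decay.

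In the remaining case, $s$ is critical and the box-crossing property holds. The upper bound in (c) follows by averaging in Lemma \ref{lem:arm}. For the lower bound, a crossing of a square of side $n+1$ implies $z+O^c(n)$ for one of $O(n)$ sites $z$ near its left side.

By duality, the two colors cannot both have exponential decay. The lower bound in (c) excludes (a) and (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
The map $s\mapsto\PP_s(A^c(n))$ is continuous and monotone. By Lemma \ref{lem:fs}, the set of $s$ at which black has exponential decay is open and decreasing, and it contains every $s$ close to $-1$. The corresponding set for white is open and increasing, and it contains every $s$ close to $1$. The two sets are disjoint. The critical values therefore form a nonempty interval $[s_1,s_2]\subset(-1,1)$. Suppose that $s_1<s_2$.

Let $H_n$ be the event that $[-n,n]^2$ has a black left--right crossing. By the box-crossing property, $\PP_{s_1}(H_n)$ and $1-\PP_{s_2}(H_n)$ are bounded away from $0$. Apply the first part of \eqref{eq:revs} and Markov's inequality. There exists $\eta>0$ such that, for large $n$, each of the bounds
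\begin{equation}\label{eq:ends}
P_{\tau,s_1}(H_n)\ge\eta,\qquad 1-P_{\tau,s_2}(H_n)\ge\eta
\end{equation}
holds with probability at least $\frac34$. By Lemma \ref{lem:arm} and translation invariance, with probability $1-O(1/n)$ we have
\begin{equation}\label{eq:all}
P_{\tau,s_2}\big(x+O^{\mathrm{black}}(n)\big)\le Cn^{-\alpha}\quad\text{for every $x$ whose tile meets $[-n,n]^2$}.
\end{equation}
For large $n$, we may thus fix $\tau$ satisfying both \eqref{eq:ends} and \eqref{eq:all}.

Let $s\in[s_1,s_2]$. The probabilities \eqref{eq:ps} are bounded away from $0$ and $1$, and $p_x'(s)\ge\pi_0$ for $s\ne0$. Let $I_x(s)$ be the $P_{\tau,s}$-probability that $x$ is pivotal for $H_n$. If $x$ is black and pivotal, then $x+O^{\mathrm{black}}(n)$ occurs. By \eqref{eq:all} and monotonicity in $s$, we have $\max_xI_x(s)\le C'n^{-\alpha}$.

We now use the influence inequality for product measures, see \cite{Tal} or the product case of \cite[Theorem 5.1]{GG}. With $h(s)=P_{\tau,s}(H_n)$, it states that
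\[
\sum_xI_x(s)\ge c'\,h(s)(1-h(s))\log\frac1{2\max_xI_x(s)},
\]
where $c'>0$ depends only on the distance of the $p_x(s)$ from $\{0,1\}$. By Russo's formula, $h'(s)\ge\pi_0\sum_xI_x(s)$ for $s\ne0$. Integrating over $[s_1,s_2]$, we find that
\[
h(s_1)[1-h(s_2)]\le\big(2C'n^{-\alpha}\big)^{c'\pi_0(s_2-s_1)}.
\]
For large $n$ this contradicts \eqref{eq:ends}. Hence $s_1=s_2$.
\end{proof}

\section{Proof of Theorem \ref{thm:af}}\label{sec:afpf}

By Corollary \ref{cor:sym}, it suffices to check weak mixing. For (ii), Salas and Sokal \cite{SS} verified Dobrushin's condition at all temperatures when $q$ exceeds twice the vertex-degree, that is, when $q>12$.

For (i) we use a comparison due to Newman \cite{New}, which we recall. Call an edge $\langle x,y\rangle$ \emph{satisfied} if $\beta\s_x\s_y>0$. Sample $\s$ from $\mu_\La^\xi$, and open each satisfied edge meeting $\La$ independently with probability $p=1-e^{-2|\beta|}$. Let $\phi$ be the wired random-cluster measure on these edges, with parameters $p$ and $q=2$. The resulting edge configuration $\omega^\xi$ has law $\phi$ conditioned on a decreasing event, namely that some spin configuration equal to $\xi$ off $\La$ satisfies all the open edges. Given $\omega^\xi$, the clusters not meeting $\La^{\mathrm c}$ independently receive one of their two satisfying assignments, chosen uniformly.

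Condition on the states of any set of edges. By the FKG inequality for $\phi$, a further edge is no more likely to be open in $\omega^\xi$ than under $\phi$ given the same states, or given any larger ones. We may therefore couple $\omega^\xi$ and $\omega^{\xi'}$ below a sample $\omega$ of $\phi$, revealing one at a time the edges incident to the $\omega$-cluster of $\La^{\mathrm c}$. When this cluster is complete, its edge-boundary is closed in all three configurations. On the remaining sites, the conditional law of the edges and spins does not depend on the boundary condition, so the two samples may be taken equal there. Hence
\[
\|\mu_\La^\xi-\mu_\La^{\xi'}\|_\Delta\le\sum_{x\in\Delta}\phi(x\leftrightarrow\La^{\mathrm c}).
\]
For $|\beta|<\beta_{\mathrm c}$, the wired connection probability decays exponentially in $\mathrm{dist}(x,\La^{\mathrm c})$, see \cite{DRT}. This proves \eqref{eq:wm}.\qed

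\section{Gaussian fields}\label{sec:gauss}

The method is not confined to Gibbs measures. We close with an application in which the only hypothesis on the correlations is a bound on the spectral density.

\begin{theorem}\label{thm:gauss}
Let $X$ be a centered stationary Gaussian field on $\TT$, invariant under $\varrho$, whose spectral density takes values in $[a,b]\subset(0,\infty)$. Then \eqref{eq:pfkg} holds for increasing local events, and for decreasing local events, with $\gamma=b/a$. The coloring of $\TT$ by the signs of $X$ has the box-crossing property.
\end{theorem}

\begin{proof}
We normalize the spectral density so that white noise has density $1$. On a finite set of sites, the covariance of $X$ lies between $aI$ and $bI$. Write $X=Y+\sqrt aZ$, where $Z$ is a standard Gaussian vector, and $Y$ is an independent Gaussian vector with covariance at most $(b-a)I$. The conditional law $P_y$ of $X$ given $Y=y$ is a product measure.

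For an event $E$ of positive probability, let $u(y)=-\log P_y(E)$ and $\nu=P_y(\cdot\mid E)$. Then $\nabla u(y)=-\nu(X-y)/a$. The relative entropy of $\nu$ with respect to $P_y$ equals $u(y)$. The entropy inequality, applied to linear functions, therefore gives $|\nu(X-y)|^2\le2au(y)$, so that $|\nabla u|^2\le2u/a$. The Gaussian logarithmic Sobolev inequality for $Y$ now gives \eqref{eq:self} for $\lambda\in[-1,0]$, with $C=(b-a)/a$. Since $0\le u(y)\le C_E(1+|y|^2)$, Step 3 of the proof of Proposition \ref{prop:rev} applies on $[-1,0]$, and yields
\[
\EE\log P_Y(E)\ge\frac ba\log\PP(E).
\]
(This is a case of Borell's inequality \cite{Bor}.) Inequality \eqref{eq:pfkg} follows as in the proof of Theorem \ref{thm:fkg}.

By duality and the symmetry $X\mapsto-X$, each color has, with probability at least $\frac12$, a path of diameter at least $5n$ meeting $B(5n)$, when $n$ is large. Covering $B(5n)$ by a bounded number of discs of radius $n$, we see that $\liminf_n\PP(A^c(n))>0$. Theorem \ref{thm:rsw}, applied to each color, completes the proof.
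\end{proof}

\end{document}
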